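\documentclass[12pt]{article}

\usepackage[english]{babel}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\bigO}[1]{\mathcal{O}(#1)}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\PM}{\mathsf{P}^{-}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}
\newtheorem{claim}{Claim}
\newtheorem{problem}{Problem}

\title{\textbf{Cereceda's conjecture \\ with five additional colours}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The proper $k$-colourings of a graph $G$ are the vertices of a graph $R_k(G)$ whose edges correspond to changing the colour of a single vertex. Cereceda conjectured in 2007 that $R_k(G)$ has diameter $\bigO{n^2}$ whenever $G$ is a $d$-degenerate graph on $n$ vertices and $k \geq d+2$. Bousquet and Heinrich proved this for $k \geq \frac{3}{2}(d+1)$.

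We prove it for $k \geq d+7$, with the almost linear bound $n^{1+o(1)}$. For graphs of maximum degree $n^{o(1)}$ we obtain an almost linear bound already for $k \geq d+3$, and this number of colours is best possible.
\end{abstract}

\section{Introduction}

Write $[k] = \{1, \dots, k\}$. By a $k$-colouring of a graph $G$ we mean a map from $V(G)$ to $[k]$ that gives different colours to adjacent vertices. A \emph{recolouring} changes the colour of one vertex so that the result is again a colouring. The \emph{reconfiguration graph} $R_k(G)$ has a vertex for each $k$-colouring of $G$, and an edge for each pair of colourings that are one recolouring apart. We call $G$ \emph{$d$-degenerate} if its vertices can be ordered so that each has at most $d$ earlier neighbours. Throughout, $d$ and $k$ are fixed, and implicit constants may depend on them.

In general $R_k(G)$ may be disconnected, and its components may have superpolynomial diameter \cite{BC}. If $G$ is $d$-degenerate and $k \geq d+2$, then $R_k(G)$ is connected \cite{CHJ, DFFV}. The central question about its diameter is the following conjecture of Cereceda \cite{thesis}.

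\begin{conjecture}\label{conj:cereceda}
If $G$ is a $d$-degenerate graph on $n$ vertices and $k \geq d+2$, then $R_k(G)$ has diameter $\bigO{n^2}$.
\end{conjecture}

For $k = d+2$ the diameter can be quadratic, even when $G$ is a path \cite{BJLPP}. For $k \geq d+3$, Bartier et al.\ \cite{BBFHMP} conjectured that it is linear. Both conjectures are open; see \cite{CWY} for a recent account.

Much is known for restricted classes. The diameter is $\bigO{n^2}$ if $k$ exceeds the treewidth by at least two \cite{BB}. It is linear for chordal graphs of bounded maximum degree if $k \geq d+4$ \cite{BoBa}. For planar graphs, Eiben and Feghali \cite{EF} gave the first subexponential bound with seven colours, and Dvo\v{r}\'ak and Feghali \cite{DF} gave a linear bound with ten. Feghali \cite{Feghali} proved the bound $n(\log n)^{\bigO{1}}$ for graphs of maximum average degree at most $k-1-\varepsilon$; see also \cite{ZL}. The average degree of a $d$-degenerate graph can, however, be close to $2d$.

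For arbitrary $d$-degenerate graphs, Cereceda \cite{thesis} obtained a quadratic bound for $k \geq 2d+1$, and Bousquet and Perarnau \cite{BP} a linear bound for $k \geq 2d+2$. Bousquet and Heinrich \cite{BH} proved the bound
\[
\mathcal{O}\big(n^{\lceil (d+1)/(k-d-1) \rceil}\big)
\]
for all $k \geq d+2$. This is quadratic when $k \geq \frac32(d+1)$, and they raised the problem of lowering the factor $\frac32$. When $k-d$ is a constant, their exponent grows linearly with $d$. We show that a constant surplus of colours already gives an almost linear diameter.

\begin{theorem}\label{thm:main}
Let $d \geq 1$, $k \geq d+7$ and $\theta = 4^{-k}$. For every $d$-degenerate graph $G$ on $n \geq 2$ vertices, $R_k(G)$ has diameter at most
\[
n \cdot \exp\big(\bigO{(\log n)^{1-\theta}}\big) = n^{1+o(1)}.
\]
\end{theorem}

Thus Conjecture \ref{conj:cereceda} holds for every $k \geq d+7$. We do not settle the five remaining values $d+2 \leq k \leq d+6$ in general. A simpler form of the argument settles four of them when the maximum degree is $n^{o(1)}$.

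\begin{theorem}\label{thm:degree}
Let $d \geq 1$, $k \geq d+3$ and $\theta = 4^{-k}$. For every $d$-degenerate graph $G$ on $n$ vertices with maximum degree $\Delta \geq 2$, $R_k(G)$ has diameter at most
\[
n \cdot \exp\big(\bigO{(\log \Delta)^{\theta}(\log n)^{1-\theta}}\big).
\]
\end{theorem}

The example of paths shows that $d+3$ cannot be replaced by $d+2$ here. In both theorems the exponent of $n$ cannot be lowered, since two colourings may differ on every vertex.

The closest earlier work is \cite{BH}, from which we take three ideas: passing to list colourings, working backwards through the degeneracy ordering, and discarding a colour once every vertex that could use it has it or sees it on an earlier neighbour. Their induction loses a factor of $n$ at each step. We make the induction local, and lose only $n^{o(1)}$. Transition zones between two colourings and local recolouring statements appear, for other classes of graphs, in \cite{BoBa, BFHR}. The hierarchy of blocks in Lemma \ref{lem:blocks} is in the spirit of the rebuilding schemes used in dynamic colouring \cite{Barba}. Our proofs are self-contained.

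\section{Proofs of Theorems \ref{thm:main} and \ref{thm:degree}}

Let $G = (V,E)$, and fix an ordering of $V$ in which each vertex has at most $d$ earlier neighbours. We call these its \emph{parents}, and we call its later neighbours its \emph{children}.

We shall prove a local statement by induction on the number of colours. Roughly, it says that two colourings that agree and are greedy outside a set $X$ can be joined by few recolourings, all close to $X$. Lemma \ref{lem:blocks} reduces this to the case where both colourings are almost greedy on $X$ as well. Lemmas \ref{lem:degree} and \ref{lem:general} reduce that case to the statement with one colour fewer. The difficulty is to do so without using up the surplus of colours at a vertex. In Lemma \ref{lem:degree} no vertex loses any of its surplus. In Lemma \ref{lem:general} a vertex may lose three colours, but at only one step of the whole induction.

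We begin by saying what ``few'' and ``close'' mean. Suppose that each vertex $v$ has an integer \emph{height} $h(v)$ and a \emph{weight} $w(v) \geq 1$, and write $w(X) = \sum_{v \in X} w(v)$. A step from a vertex $u$ to a neighbour $v$ has \emph{length} $\max\{1, h(v)-h(u)\}$. Let $\dist(u,v)$ be the least length of a walk in $G$ from $u$ to $v$. This function satisfies the triangle inequality but need not be symmetric. Put $\dist(X,v) = \min_{u \in X} \dist(u,v)$ and $N_r(X) = \{v \in V : \dist(X,v) \leq r\}$. Reversing a step of length $\lambda$ from $u$ to $v$ gives a step of length at most $2\lambda + h(u) - h(v)$. Hence
\begin{equation}\label{eq:walk}
\dist(u,v) \leq r \quad \Longrightarrow \quad h(v) \leq h(u) + r \ \text{ and } \ \dist(v,u) \leq 2r + h(u) - h(v).
\end{equation}
We need heights, weights and integers $\Lambda \geq 2$ and $H \geq 1$ such that
\begin{itemize}
\item[(W1)] $w(V) \leq 2n \leq \Lambda^H$, and all heights lie between $0$ and $H$;
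\item[(W2)] every step from a parent to a child has length $1$;
\item[(W3)] $w(N_r(X)) \leq \Lambda^r w(X)$ for all $X \subseteq V$ and all integers $r \geq 0$.
\end{itemize}
For Theorem \ref{thm:degree} we take $h \equiv 0$, $w \equiv 1$, $\Lambda = \Delta+1$ and $H = \lceil \log_\Lambda 2n \rceil$, so that $\dist$ is the usual distance. For Theorem \ref{thm:main} we use our first lemma.

\begin{lemma}\label{lem:weights}
There are heights and weights satisfying \textup{(W1)--(W3)} with $\Lambda = (2d)^5$ and $H = \lceil \log_{2d} 2n \rceil$.
\end{lemma}

\begin{proof}
Going backwards through the ordering, define
\[
w(u) = 1 + \frac{1}{2d} \sum_{v \text{ child of } u} w(v) \qquad \text{and} \qquad h(u) = \lfloor \log_{2d} w(u) \rfloor.
\]
Summing over $u$ gives $w(V) \leq n + w(V)/2$, and (W1) follows. A child $v$ of $u$ has $w(v) \leq 2d\,w(u)$, which gives (W2).

Let $z = (2d)^{-4}$, and give a walk of length $\lambda$ that ends at $v$ the value $z^\lambda w(v)$. The steps from $u$ to its children have total value at most $2dz\,w(u) \leq w(u)/8$. If the step from $u$ to a parent $v$ has length $\lambda$, then $w(v) \leq (2d)^{\lambda+1} w(u)$, so its value is at most $w(u)/(2d)^2$. Hence all steps from $u$ together have value at most $w(u)/2$. The walks with $j$ steps that start in $X$ therefore have total value at most $2^{-j} w(X)$. It follows that $z^r w(N_r(X)) \leq 2w(X)$, which gives (W3) for $r \geq 1$. The case $r = 0$ is trivial.
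\end{proof}

Let $q \leq k$. A \emph{$q$-instance} consists of a set $U \subseteq V$ and a list $L(v) \subseteq [q]$ for each $v \in U$. Its \emph{colourings} are the proper colourings of $G[U]$ from these lists. When an instance is given, the words vertex, parent and child refer to members of $U$, but distances, weights and the sets $N_r(X)$ are always computed in $G$. A \emph{tail} is a final segment of $U$ in the ordering. The \emph{slack} of $v$ is $|L(v)|$ minus the number of parents of $v$.

Let $\gamma$ be any map from $U$ to $[q]$. A colour is \emph{free} at $v$ if it belongs to $L(v)$ and appears on no parent of $v$. The number of free colours is at least the slack, and $\gamma$ is a colouring if and only if $\gamma(v)$ is free at $v$ for all $v$. We say that $v$ \emph{skips} the free colours that are smaller than $\gamma(v)$. The \emph{reserve} of $v$ in $\gamma$ is its slack minus the number of colours it skips. Observe that in a colouring, a vertex of reserve at least $j$ has none of the $j-1$ largest colours.

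Next we define the \emph{demand} $\sigma_q(v)$ of a vertex. For Theorem \ref{thm:degree}, let $\sigma_q(v) = 3$ for all $q$ and $v$. For Theorem \ref{thm:main}, let the \emph{type} of $v$ be the member of $[k]$ that is congruent to $\lfloor h(v)/(13k) \rfloor$ modulo $k$, and let
\[
\sigma_q(v) = \begin{cases} 7 & \text{if the type of $v$ is at most $q$,} \\ 4 & \text{otherwise.} \end{cases}
\]
A $q$-instance is \emph{admissible} if each vertex $v$ has slack at least $\sigma_q(v)$. In a $q$-instance, the \emph{deficit} of $v$ is $\sigma_q(v)$ minus its reserve, and $v$ is \emph{tame} if its deficit is at most $0$. Thus, in an admissible instance, a vertex that has its least free colour is tame.

Two colourings are \emph{$(X,r)$-linked} if one can be turned into the other by at most $\Lambda^r w(X)$ recolourings, all of vertices in $N_r(X)$. The induction uses the following two statements, where $r$ is a positive integer.
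\begin{description}
\item[$\PP(q,r)$:] Let $X \subseteq V$, and let $\alpha$ and $\beta$ be colourings of an admissible $q$-instance. If they agree outside $X$ and every vertex outside $X$ is tame in both, then they are $(X,r)$-linked.
\item[$\PM(q,r)$:] The same holds under the additional hypothesis that every vertex of $X$ has deficit at most $1$ in both colourings.
\end{description}
Both statements remain true when $r$ is increased.

We shall modify instances in two ways. To \emph{fix} a set $S$ of coloured vertices is to delete $S$ and to remove from each remaining list $L(v)$ the colours of the parents of $v$ in $S$. This leaves the free colours unchanged and does not decrease any slack or reserve. A sequence of recolourings in the new instance is valid in the old one, provided that no vertex receives the colour of one of its children in $S$. Secondly, we may delete from $L(v)$ a colour that $v$ does not have. This lowers the slack of $v$ by one. It leaves the reserve unchanged if the colour was skipped, and lowers it by one otherwise.

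The next two lemmas are direct applications of these operations.

\begin{lemma}\label{lem:local}
Suppose that $\PP(q,r)$ or $\PM(q,r)$ holds. Let $T$ be a tail of a $q$-instance, and let $\alpha$ and $\beta$ be colourings that agree outside $T \cap X$. If the hypotheses of that statement on slack and deficit hold at the vertices of $T \cap N_{r+1}(X)$, then $\alpha$ and $\beta$ are $(X,r)$-linked by recolourings of vertices of $T$.
\end{lemma}

\begin{proof}
Fix all vertices outside $T \cap N_{r+1}(X)$ and apply the statement. By (W2), no fixed vertex is a child of a vertex of $T \cap N_r(X)$.
\end{proof}

When no tail is mentioned, we use Lemma \ref{lem:local} with $T = U$.

\begin{lemma}\label{lem:first}
Suppose that $\PP(q-1,r)$ holds. Let $\gamma$ and $\delta$ be colourings of a $q$-instance that agree outside a set $Y$ and satisfy $\delta^{-1}(1) \subseteq \gamma^{-1}(1)$. If every vertex $v$ of $N_{r+2}(Y)$ has reserve at least $\sigma_{q-1}(v)$ in $\gamma$, then $\gamma$ and $\delta$ are $(Y,r+2)$-linked.
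\end{lemma}

\begin{proof}
Fix $I = \gamma^{-1}(1)$ and delete colour $1$ from the lists that still contain it. In each such list it was skipped in $\gamma$, so no reserve in $\gamma$ decreases. After renumbering the colours we have a $(q-1)$-instance, of which both $\gamma$ and $\delta$ give colourings. They have equal reserves outside $N_1(Y)$, and slack is never smaller than reserve. So Lemma \ref{lem:local}, applied with $N_1(Y)$, turns $\gamma$ into $\delta$ outside $I$. Since $I$ is independent, we can then give the vertices of $I \cap Y$ their colours in $\delta$ one at a time. We have used at most $\Lambda^{r+1} w(Y) + |Y| \leq \Lambda^{r+2} w(Y)$ recolourings.
\end{proof}

A change to a greedy colouring may propagate arbitrarily far. The next two lemmas show that it can be stopped within $2k$ steps at the price of one unit of reserve. The idea is to restore the colour classes one at a time, in increasing order, as we move away from the change.

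\begin{lemma}\label{lem:wall}
Let $\gamma \colon U \to [q]$, and let $f \colon U \to \mathbb{Z} \cup \{\infty\}$ satisfy $f(v) \leq f(u)+1$ whenever $u$ is a parent of $v$. Put $F = \{v : 2\gamma(v) \leq f(v)\}$, and call a colour $c$ \emph{low} for $v$ if $2c \leq f(v)+1$.
\begin{itemize}
\item[\textup{(i)}] If $v \in F$, then $\gamma(v)$ is low for every parent of $v$, and every parent of $v$ with a smaller colour lies in $F$.
\item[\textup{(ii)}] If $v \notin F$ and $c$ is a low colour for $v$ other than the largest one, then $c < \gamma(v)$ and every parent of $v$ with colour $c$ lies in $F$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $u$ be a parent of $v$. In (i) we have $2\gamma(v) \leq f(v) \leq f(u)+1$, which gives both assertions. In (ii) we have $2c \leq f(v)-1$, and $f(v)-1$ is smaller than $2\gamma(v)$ and at most $f(u)$.
\end{proof}

For a set $Z$ of vertices of an instance, let $Z^+$ consist of the vertices that can be reached from $Z$ by at most $2k$ steps from parent to child. Thus $Z \subseteq Z^+ \subseteq N_{2k}(Z)$.

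\begin{lemma}\label{lem:patch}
Let $Z$ be a set of vertices of an admissible $q$-instance, and let $\gamma \colon U \to [q]$. Suppose that $\gamma(v)$ is free at $v$ for every $v \notin Z$, and that every vertex of $Z^+ \setminus Z$ has reserve at least $2$. Then we can construct a colouring one vertex at a time, following the ordering and giving each vertex of $Z$ any free colour we wish, so that in comparison with $\gamma$
\begin{itemize}
\item[\textup{(i)}] each vertex outside $Z^+$ keeps its colour and loses no reserve;
\item[\textup{(ii)}] each vertex of $Z^+ \setminus Z$ loses at most one unit of reserve, and has colour $1$ only if it has colour $1$ in $\gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:wall}, where $f(v)$ is the least number of steps from parent to child that lead from $Z$ to $v$. The set $F$ is disjoint from $Z$ and contains every vertex outside $Z^+$. Let the vertices of $F$ keep their colours, and give each vertex outside $F \cup Z$ its least free colour that is not low.

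Let $v \in F$. As $f(v) \geq 2$, no parent of $v$ lies in $Z$. By Lemma \ref{lem:wall}(i), $\gamma(v)$ is still free at $v$, and every colour that $v$ now skips was skipped in $\gamma$.

Let $v \notin F \cup Z$. By Lemma \ref{lem:wall}(ii), all but at most one of the low colours that are now free at $v$ were skipped in $\gamma$. Since $v$ had reserve at least $2$, some free colour is not low, and $v$ loses at most one unit of reserve. Finally, colour $1$ is low for $v$ because $f(v) \geq 1$.
\end{proof}

We refer to this construction as \emph{patching $\gamma$ on $Z$}. We patch \emph{greedily} if each vertex of $Z$ takes its least free colour. Patching only defines a colouring; it does not provide recolourings that lead to it.

We can now carry out the first half of the induction step.

\begin{lemma}\label{lem:blocks}
If $\PM(q,r)$ holds, then $\PP(q,r')$ holds for some $r' = \bigO{r + \sqrt{rH}}$.
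\end{lemma}

\begin{proof}
Put $\ell = \lceil \sqrt{H/r}\, \rceil$, $m = \Lambda^{\lceil H/\ell \rceil}$ and $r_j = (j+1)(r+2k+2)$. By (W1) we have $m^\ell \geq n$. Consider an admissible $q$-instance.

\begin{claim}\label{cl:blocks}
Let $T$ be a tail, let $X \subseteq T$ with $|X| \leq m^j$, and put $A = T \cap N_{r_j}(X)$. Let $\alpha$ be a colouring in which the vertices of $A \setminus X$ are tame. By at most $(j+1)m\Lambda^{r_j} w(X)$ recolourings of vertices of $A$, we can turn $\alpha$ into a colouring in which every vertex of $A$ has deficit at most $1$ and no vertex outside $A$ has lost reserve.
\end{claim}

\begin{proof}[Proof of Claim]
We use induction on $j$. There is nothing to prove if $X$ is empty. Let $j = 0$ and $X = \{x\}$, and let $c$ be the least free colour at $x$. Patch $\alpha$ on the set of children of $x$, giving each its least free colour other than $c$. Apply Lemma \ref{lem:local} with $\PM(q,r)$, the set $N_{2k+1}(X)$ and the tail of vertices after $x$. This takes us from $\alpha$ to the patched colouring by at most $\Lambda^{r+2k+1} w(X)$ recolourings in $A$. Now give $x$ the colour $c$. Then $x$ is tame, and its children skip no colour except possibly $\alpha(x)$, as required.

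Let $j \geq 1$. Choose tails $T = T_1 \supseteq \dots \supseteq T_m \supseteq T_{m+1} = \emptyset$ such that each set $X_i = X \cap (T_i \setminus T_{i+1})$ has at most $m^{j-1}$ vertices. Put $Y = N_{r_{j-1}}(X)$ and $Y' = N_{r_{j-1}+2k}(X)$. For $0 \leq i \leq m$, obtain $\gamma_i$ by patching $\alpha$ greedily on $Z = T_{i+1} \cap Y$. The vertices of $Z^+ \setminus Z$ lie in $A \setminus X$, so they are tame in $\alpha$. Therefore, in $\gamma_i$, the vertices of $T_{i+1} \cap Y$ are tame, those of $T_{i+1} \cap Y'$ have deficit at most $1$, and all others keep their colour and lose no reserve. In particular $\gamma_m = \alpha$, and $\gamma_0$ is a colouring of the required kind.

We pass from $\gamma_i$ to $\gamma_{i-1}$ as follows. The vertices of $(T_i \cap Y) \setminus X_i$ are tame in $\gamma_i$, so the induction hypothesis applies to $T_i$, $X_i$ and $\gamma_i$. Let $\delta$ be the colouring it produces. The colourings $\delta$ and $\gamma_{i-1}$ agree with $\alpha$ outside $T_i \cap Y'$. In both, the vertices of $T_i \cap Y'$ have deficit at most $1$ and the other vertices of $T_i \cap A$ are tame. As $N_{r+1}(Y') \subseteq N_{r_j}(X)$, Lemma \ref{lem:local} takes us from $\delta$ to $\gamma_{i-1}$ by at most $\Lambda^r w(Y') \leq \Lambda^{r_j} w(X)$ recolourings in $A$. The total number of recolourings is at most
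\[
\sum_{i=1}^m \Big( jm\Lambda^{r_{j-1}} w(X_i) + \Lambda^{r_j} w(X) \Big) \leq (j+1)m\Lambda^{r_j} w(X). \qedhere
\]
\end{proof}

Now let $X$, $\alpha$ and $\beta$ be as in $\PP(q,r')$; we may assume that $X \subseteq U$. Apply Claim \ref{cl:blocks} to both colourings with $T = U$ and $j = \ell$. The resulting colourings satisfy the hypotheses of $\PM(q,r)$ for the set $N_{r_\ell}(X)$. Hence $\alpha$ and $\beta$ are joined by at most $(2(\ell+1)m + \Lambda^r)\Lambda^{r_\ell} w(X)$ recolourings in $N_{r_\ell+r}(X)$. We may take $r' = r_\ell + r + \lceil H/\ell \rceil + \ell + 2$.
\end{proof}

We give the second half of the induction step first in the setting of Theorem \ref{thm:degree}. While colour $1$ is held fixed, we build a band around $X$ in which colour $q$ has priority and colour $1$ is absent. The band then allows us to hold colour $q$ fixed and to change everything inside.

\begin{lemma}\label{lem:degree}
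In the setting of Theorem \ref{thm:degree}, let $3 \leq q \leq k$. If $\PP(q-1,r)$ holds, then $\PM(q,r')$ holds for some $r' = \bigO{r}$.
\end{lemma}

\begin{proof}
We may assume that $r \geq 10k$. Let $X$, $\alpha$ and $\beta$ be as in $\PM(q,r')$, and put $D = N_{2r}(X)$ and $B = N_{4r}(X) \setminus D$. Since distances are symmetric, $N_{r+2}(B^+)$ is disjoint from $X$.

Patch $\alpha$ on $B$, and at the same time build an independent set $K$. When a vertex of $B \cup D$ is reached, put it in $K$ if colour $q$ is free at it and it has no parent in $K$. A vertex of $B$ takes colour $q$ if it is in $K$, and its least free colour other than $1$ if it is not. Call the result $\alpha'$. Let $\beta'$ agree with $\beta$ on $X$ and with $\alpha'$ elsewhere. This is a colouring because no edge joins $X$ to $B^+$. By Lemma \ref{lem:first}, $\alpha$ and $\alpha'$ are $(B^+,r+2)$-linked, and so are $\beta$ and $\beta'$.

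In both $\alpha'$ and $\beta'$, the vertices of $D$ and of $B \setminus K$ have reserve at least $2$, so they do not have colour $q$. We may therefore recolour $K \cap D$ with $q$ in both. After this, $q$ is not free at any vertex of $(B \cup D) \setminus K$. Fix all vertices of colour $q$ and delete $q$ from all lists. No vertex of $B \cup D$ loses slack. Reorder the remaining colours as $2 < \dots < q-1 < 1$. Then the remaining vertices of $B \setminus N_{2r+1}(X)$ skip no colour. So Lemma \ref{lem:local}, with $\PP(q-1,r)$ and the set $N_{2r+1}(X)$, joins the two colourings. By (W3), $\alpha$ and $\beta$ are $(X,7r)$-linked.
\end{proof}

For Theorem \ref{thm:main} this argument fails, because a vertex of the band may be a parent of a vertex of $X$ of much smaller height. We deal with the heights in stages, from the bottom up. At each stage we build a band that reaches only up to a certain height, and close it off at the top by means of Lemma \ref{lem:wall}. We use it to make the lower part of $X$ tame, after which a taller band can be built inside. Closing off a band costs three colours, but only at vertices of type $q$.

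\begin{lemma}\label{lem:general}
In the setting of Theorem \ref{thm:main}, let $3 \leq q \leq k$. If $\PP(q-1,r)$ holds, then $\PM(q,r')$ holds for some $r' = \bigO{r + \sqrt{rH}}$.
\end{lemma}

\begin{proof}
We may assume that $r \geq 10k$, and that $q \geq 4$, since otherwise an admissible instance has no vertices. Let $X$, $\alpha$ and $\beta$ be as in $\PM(q,r')$, and write $\rho(v) = \dist(X,v)$. Call a vertex \emph{marked} if it has type $q$. A marked vertex has $\sigma_q = 7$ and $\sigma_{q-1} = 4$, and every other vertex has $\sigma_{q-1} = \sigma_q$. By (W2), both $\rho$ and $h$ increase by at most one from a parent to a child.

Let $\eta$ be the least multiple of $13k^2$ with $\eta \geq \sqrt{rH}$, and put $t_i = 13k(q-2k) + i\eta$. Every vertex with $t_i \leq h(v) < t_i + 13k$ is marked. Also $-2\eta \leq t_0 \leq -13k$. Let $p$ be the least integer with $t_p > H$, so that $1 \leq p \leq H/\eta + 3$. For $0 \leq i \leq p$, define
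\begin{align*}
s_i &= \eta + 5r(p-i+1), \\
D_i &= \{v : \rho(v) \leq s_i\}, \\
B_i &= \{v : s_i < \rho(v) \leq s_i + 2r \text{ and } h(v) \leq t_i\}.
\end{align*}
For $1 \leq i \leq p$ and $v \in N_{2r}(B_i)$ we have
\begin{equation}\label{eq:sep}
\rho(v) \leq s_{i-1} - r, \qquad \text{and} \qquad \rho(v) \geq 2 \ \text{ if } \ h(v) \geq t_{i-1}.
\end{equation}
The first part is the triangle inequality. If the second failed, then by \eqref{eq:walk} some $u \in B_i$ would have $\rho(u) \leq 1 + 4r + \eta \leq s_i$, which is false.

Let $x_0, \dots, x_p$ be alternately $q-1$ and $q$. A vertex of reserve at least $3$ has neither of these colours, so exchanging their order has no effect on any reserve that is at least $3$. We say that we patch \emph{with $x_i$ last} if we apply Lemma \ref{lem:patch} with these two colours ordered so that $x_i$ is the larger. In that case a vertex outside $Z$ whose reserve was at least $3$ does not receive colour $x_i$.

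Our first task is to define the colourings that contain the bands.

\begin{claim}\label{cl:bands}
There are colourings $\alpha = \alpha_0, \alpha_1, \dots, \alpha_p$ and $\beta = \beta_0, \beta_1, \dots, \beta_p$ and independent sets $K_1, \dots, K_p$ such that the following hold for $1 \leq i \leq p$ and $\phi \in \{\alpha, \beta\}$.
\begin{itemize}
\item[\textup{(a)}] $\alpha_i$ agrees with $\beta_i$ outside $D_i$, and $\phi_i$ agrees with $\phi_{i-1}$ outside $D_{i-1}$.
\item[\textup{(b)}] In $\phi_i$, every vertex of $D_i$ has reserve at least $3$, and no vertex of $D_{i-1}$ has colour $x_{i-1}$.
\item[\textup{(c)}] $K_i$ consists of the unmarked vertices of $B_i \cup D_i$ of height at most $t_i$ at which $x_i$ is free in $\alpha_i$ and which have no parent in $K_i$. In $\alpha_i$, the vertices of $B_i \cap K_i$ have colour $x_i$, and each vertex of $B_i \setminus K_i$ has its least free colour other than $1$.
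\item[\textup{(d)}] Let $h(v) > t_{i-1} + 7k$. If $\phi_i(v) = 1$, then $\phi(v) = 1$. If $v \notin K_i$, then $v$ has deficit at most $1$ in $\phi_i$. If $v \notin N_{2k}(B_i)$, then $v$ has the same colour in $\phi_i$ as in $\phi$, and no smaller reserve.
\end{itemize}
\end{claim}

By \eqref{eq:walk}, property (d) implies the following.
\begin{itemize}
\item[(e)] Every vertex of height more than $t_i + 2k$ has the same colour in $\phi_i$ as in $\phi$, and no smaller reserve.
\end{itemize}
Note that (e) and the first parts of (a) and (b) also hold for $i = 0$.

\begin{proof}[Proof of Claim]
We proceed by induction on $i$. To obtain $\alpha_i$, patch $\alpha_{i-1}$, with $x_{i-1}$ last, on
\[
Z = B_i \cup \{v \in D_i : h(v) \leq t_{i-1} + 2k\}.
\]
This is allowed because $Z^+ \subseteq D_{i-1}$. As we go through the ordering, we define $K_i$ and colour $B_i$ according to (c), and we give each other vertex of $Z$ its least free colour. No vertex of $D_{i-1}$ receives colour $x_{i-1}$.

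Let $h(v) > t_{i-1} + 4k$. If $v \in Z^+$, then $v \in N_{2k}(B_i)$, so $v \notin X$ by \eqref{eq:sep} and $v$ is tame in $\alpha_{i-1}$ by (e). It now follows from (e) and Lemma \ref{lem:patch} that $\alpha_i$ satisfies (d), even with $4k$ in place of $7k$. Hence, in $\alpha_i$, a vertex $v \in D_i$
\begin{itemize}
\item is tame if $h(v) \leq t_{i-1} + 2k$;
\item is marked and has deficit at most $2$ if $t_{i-1} + 2k < h(v) \leq t_{i-1} + 4k$;
\item has deficit at most $1$ otherwise, since then $v \notin Z$.
\end{itemize}
This gives (b) for $\alpha_i$.

Next, let $\mu$ be the map that agrees with $\beta$ on $X$ and with $\alpha_i$ elsewhere, and put
\[
W = \{v : \rho(v) \leq 1 \text{ and } h(v) \leq t_{i-1} + 5k\}.
\]
Let $v \notin W$. If $\rho(v) \geq 2$, then $\mu$ agrees with $\alpha_i$ on $v$ and its parents. If $\rho(v) \leq 1$, then $v$ and its parents have height more than $t_{i-1} + 4k$, and they lie outside $N_{2k}(B_i)$ by \eqref{eq:sep}. So $\mu$ agrees with $\beta$ on them. In both cases $\mu(v)$ is free at $v$. A vertex of $W^+ \setminus W$ lies in $D_i$ and has height at most $t_{i-1} + 7k$. In $\mu$ it is therefore tame, or marked with deficit at most $2$, and so its reserve is at least $4$.

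Obtain $\beta_i$ by patching $\mu$ greedily on $W$. Properties (a) and (b) follow. A vertex $v$ of height more than $t_{i-1} + 7k$ lies outside $W^+$. If $\rho(v) \leq 1$, then it has its colour from $\beta$ and at least the same reserve, so (d) holds at $v$. If $\rho(v) \geq 2$, then (d) is inherited from $\alpha_i$, because $v$ has the same colour and reserve in $\alpha$ and in $\beta$.
\end{proof}

The next claim says that the band $B_i$ allows us to change the lower part of $D_i$ at will. Call a colouring \emph{$i$-enclosed} if it agrees with $\alpha_i$ outside $D_i$ and does not use $x_i$ on $D_i$.

\begin{claim}\label{cl:inside}
Let $1 \leq i \leq p$, and let $\gamma$ and $\delta$ be $i$-enclosed colourings that agree at all heights above $t_i + 10k$. Suppose that every marked vertex of height more than $t_i + 10k$ has deficit at most $1$ in $\gamma$. Then $\gamma$ and $\delta$ are $(X,s_0)$-linked.
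\end{claim}

\begin{proof}[Proof of Claim]
In both colourings, first recolour the vertices of $K_i \cap D_i$ with $x_i$. To see that this is valid, let $v \in K_i \cap D_i$. Since $x_i$ is free at $v$ in $\alpha_i$, it lies in $L(v)$ and appears on no parent outside $D_i$. A child of $v$ outside $D_i$ lies in $B_i \setminus K_i$ or has height more than $t_i$. By (c) or (d) it has reserve at least $3$ in $\alpha_i$, so its colour is not $x_i$. Inside $D_i$, only the independent set $K_i$ receives $x_i$.

Apply Lemma \ref{lem:wall} to $\gamma$ with $f(v) = h(v) - t_i - 11k$. The resulting set $F$ contains every vertex of height at least $t_i + 13k$, and no vertex of height at most $t_i + 11k + 1$. Let $J$ be the set of vertices $v$ with $s_i < \rho(v) \leq s_i + 2r$ and $\alpha_i(v) = 1$. By (c), these have height more than $t_i$. The two colourings agree on $F \cup J$, and they use $x_i$ on the same vertices.

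Fix $F$, $J$ and all vertices of colour $x_i$. Then delete from each remaining list $L(v)$ the colour $x_i$ and the colours of the children of $v$ in $F \cup J$. Finally, reorder the colours so that $1$ becomes the largest; this does not decrease the reserve of a vertex whose colour is not $1$. We obtain a $(q-1)$-instance. Our two colourings restrict to it, and every sequence of recolourings in it is valid in the original instance.

Let $v$ be a remaining vertex with $\rho(v) \leq s_i + 2r$, and call it \emph{outer} if $\rho(v) \geq s_i + 2$. In both colourings, an outer vertex and its parents are coloured as in $\alpha_i$, and its colour is not $1$. We show that $v$ has slack at least $\sigma_{q-1}(v)$, and reserve at least $\sigma_{q-1}(v)$ if it is outer. Only the deletions made after fixing can cause a loss. There are three cases.

\medskip
\noindent Case 1: $h(v) < t_i$.

No child of $v$ lies in $F \cup J$, so at most the colour $x_i$ is deleted. If $v$ is unmarked, then $v \notin K_i$ and (c) show that $x_i$ is absent from its list once the fixing is done, so nothing is lost. If $v$ is marked, its slack remains at least $6$. If $v$ is outer, then it lies in $B_i \setminus K_i$, so it skips no colour in the new order and its reserve equals its slack.

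\medskip
\noindent Case 2: $t_i \leq h(v) \leq t_i + 11k$.

Here $v$ is marked and has no child in $F$, so at most the two colours $x_i$ and $1$ are deleted. Its slack remains at least $5$. If $v$ is outer, then its reserve was at least $6$ by (d), and it remains at least $4$.

\medskip
\noindent Case 3: $h(v) > t_i + 11k$.

As $v \notin F$, it is marked, and its reserve in $\gamma$ is at least $6$ by hypothesis. Neither $v$ nor any of its parents lies in $K_i$. Colour $1$ is low for $v$, so by Lemma \ref{lem:wall}(i) every deleted colour other than $x_i$ is low for $v$. By Lemma \ref{lem:wall}(ii), all but at most one of the low colours that remain in the list after fixing are skipped. The reserve therefore drops by at most $2$. So the slack of $v$ remains at least $4$, and so does its reserve if $v$ is outer.

\medskip
We can now apply Lemma \ref{lem:local} with $\PP(q-1,r)$ and the set $N_{s_i+1}(X)$. Since $s_0 \geq s_i + 5r$, all recolourings take place in $N_{s_0}(X)$, and there are at most $(2\Lambda^{s_i} + \Lambda^{s_i+r+1}) w(X) \leq \Lambda^{s_0} w(X)$ of them.
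\end{proof}

It remains to pass from one band to the next.

\begin{claim}\label{cl:step}
Let $0 \leq i < p$ and $\phi \in \{\alpha, \beta\}$. There are colourings $\gamma$ and $\delta$ such that consecutive members of the sequence $\phi_i, \gamma, \delta, \phi_{i+1}$ are $(X,s_0)$-linked.
\end{claim}

\begin{proof}[Proof of Claim]
Obtain $\gamma$ by patching $\phi_i$ greedily, with $x_i$ last, on
\[
Z = \{v : \rho(v) \leq s_i - r \text{ and } h(v) \leq t_i + 2k\}.
\]
This is allowed by (b), since $Z^+ \subseteq D_i$. The colouring $\gamma$ agrees with $\phi_i$ outside $D_i$ and does not use $x_i$ on $D_i$. At heights above $t_i + 4k$ it agrees with $\phi_i$, and hence with $\phi$. Moreover,
\begin{equation}\label{eq:clean}
\text{every vertex $v$ of $N_{2r}(B_{i+1})$ has reserve at least $\sigma_{q-1}(v)$ in $\gamma$.}
\end{equation}
Indeed, if $h(v) \leq t_i + 2k$, then $v \in Z$ by \eqref{eq:sep}, and so $v$ is tame. Otherwise $v \notin X$ by \eqref{eq:sep}, so $v$ is tame in $\phi_i$ by (e). It loses at most one unit of reserve, and only if $h(v) \leq t_i + 4k$, in which case it is marked.

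Let $\mu$ be the map that agrees with $\phi_{i+1}$ at heights above $t_i + 7k$ and with $\gamma$ elsewhere. By (d), $\mu$ agrees with $\gamma$ outside $N_{2k}(B_{i+1})$, and $\mu^{-1}(1) \subseteq \gamma^{-1}(1)$. By (b), $\mu$ does not use $x_i$ on $D_i$. Put
\[
W = \{v \in N_{2k+1}(B_{i+1}) : h(v) \leq t_i + 8k\} \qquad \text{and} \qquad Y = N_{4k+1}(B_{i+1}).
\]
Then $W^+ \subseteq Y \subseteq D_i$, and the vertices of $W^+$ have height at most $t_i + 10k$. Let $v \notin W$. If $v \notin N_{2k+1}(B_{i+1})$, then $\mu$ agrees with $\gamma$ on $v$ and its parents. Otherwise $h(v) > t_i + 8k$, and $\mu$ agrees with $\phi_{i+1}$ on them. In both cases $\mu(v)$ is free at $v$. If in addition $v \in W^+$, then its reserve in $\mu$ is at least $4$. This follows from \eqref{eq:clean} in the first case, and from (d) in the second, where $v$ is marked.

Obtain $\delta$ by patching $\mu$ on $W$, giving each vertex of $W$ its least free colour other than $1$. Every vertex of $W^+$ then has reserve at least $3$, so $\delta$ does not use $x_i$ on $D_i$. Furthermore, $\delta$ agrees with $\gamma$ outside $Y$, it agrees with $\phi_{i+1}$ at heights above $t_i + 10k$, and $\delta^{-1}(1) \subseteq \gamma^{-1}(1)$.

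As $N_{r+2}(Y) \subseteq N_{2r}(B_{i+1})$, Lemma \ref{lem:first} and \eqref{eq:clean} show that $\gamma$ and $\delta$ are $(Y,r+2)$-linked. Since $Y \subseteq N_{s_i-2r}(X)$, they are $(X,s_0)$-linked. If $i = 0$, then no vertex has height at most $t_0 + 10k$, so $\gamma = \phi_0$ and $\delta = \phi_1$, and we are done. If $i \geq 1$, then all four colourings are $i$-enclosed by (a) and (b). By (d), the marked vertices of height more than $t_i + 10k$ have deficit at most $1$ in both $\phi_i$ and $\phi_{i+1}$. So Claim \ref{cl:inside} applies to the pair $\phi_i, \gamma$ and to the pair $\phi_{i+1}, \delta$.
\end{proof}

The colourings $\alpha_p$ and $\beta_p$ are $p$-enclosed, and no vertex has height more than $t_p$. By Claim \ref{cl:inside} they are $(X,s_0)$-linked. Together with Claim \ref{cl:step}, this joins $\alpha$ to $\beta$ by $6p+1$ such links. Since $6p+1 \leq s_0 \leq \Lambda^{s_0}$, we may take
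\[
r' = 2s_0 \leq 2\eta + 10r(H/\eta + 4) = \bigO{r + \sqrt{rH}}. \qedhere
\]
\end{proof}

Both theorems now follow by the same computation.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:degree}]
An admissible $2$-instance has no vertices, so $\PP(2,1)$ holds. Suppose that $3 \leq q \leq k$ and that $\PP(q-1,r)$ holds with $r = \bigO{H^{1-\varepsilon}}$, where $0 < \varepsilon \leq 1$. By Lemma \ref{lem:degree} or Lemma \ref{lem:general}, $\PM(q,r')$ holds with $r' = \bigO{H^{1-\varepsilon/2}}$. By Lemma \ref{lem:blocks}, $\PP(q,r'')$ holds with $r'' = \bigO{H^{1-\varepsilon/4}}$. By induction, $\PP(k,r)$ holds for some $r = \bigO{H^{1-\theta}}$.

Consider the $k$-instance with $U = V$ in which every list is $[k]$. Every vertex has slack at least $k-d$, so the instance is admissible. Taking $X = V$, we find that any two $k$-colourings of $G$ are joined by at most
\[
\Lambda^r w(V) \leq 2n \cdot \exp\big(\bigO{H^{1-\theta} \log \Lambda}\big)
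\]
recolourings. For Theorem \ref{thm:main} we have $\Lambda = \bigO{1}$ and $H = \bigO{\log n}$. For Theorem \ref{thm:degree} we have $\log \Lambda = \bigO{\log \Delta}$ and $H = \bigO{\log n / \log \Delta}$. This gives the stated bounds.
\end{proof}

\section{Final remarks}

Since $\PP(k,r)$ is a statement about lists, Theorem \ref{thm:main} also holds for colourings from any lists $L(v) \subseteq [k]$ in which each vertex has at least seven more colours than parents. Likewise, Theorem \ref{thm:degree} holds for such lists with three more colours than parents.

The constant $7$ arises as follows. A slack of three allows us to patch a colouring and still leave one colour unused. A fourth is needed because consecutive bands use different colours. The last three are spent in Claim \ref{cl:inside} on closing off a band. In view of Theorem \ref{thm:degree} and the conjecture of Bartier et al.\ \cite{BBFHMP}, we expect that only the first three are necessary.

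\begin{problem}
Does $R_{d+3}(G)$ have diameter at most $n^{1+o(1)}$ for every $d$-degenerate graph $G$ on $n$ vertices?
\end{problem}

The case $k = d+2$ needs a different idea, because the local statement is then false. For a $3$-colouring of a path, count each edge as $+1$ or $-1$ according to whether the colour goes up or down modulo $3$. The sum between two vertices cannot change until one of them is recoloured. So the pattern $1,2,3,1,2,3,1$ in the middle of a long path cannot be replaced by $1,2,1,2,1,2,1$ using only nearby recolourings. The following weakening of Conjecture \ref{conj:cereceda} would be a natural next step.

\begin{problem}
Is there a constant $c$, independent of $d$, such that $R_{d+2}(G)$ has diameter $\bigO{n^c}$ for every $d$-degenerate graph $G$ on $n$ vertices?
\end{problem}

\end{document}
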